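\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\MM}{\mathcal M}
\newcommand{\VV}{\mathcal V}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\Hu}{\mathcal H_{\mathrm u}}
\newcommand{\Hi}{\mathsf H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\pt}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\dom}{\operatorname{Dom}}
\newcommand{\diag}{\operatorname{diag}}
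\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\VMO}{\mathrm{VMO}}

\begin{document}

\title[Half-wave maps of infinite energy]{Half-wave maps of infinite energy: global well-posedness in VMO and non-uniqueness of weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the one-dimensional half-wave maps equation, with target $\Sp$ or a complex Grassmannian, has a global continuous flow on the class of all maps of locally vanishing mean oscillation. No smallness and no condition at spatial infinity are imposed. In particular, every continuous map on the line or the circle launches a global weak solution, which is the unique limit of smooth solutions. Earlier global results require finite energy. A single jump between two H\"older continuous pieces destroys this property at every time $t\neq0$.

We also show that weak solutions are not unique. For every $\alpha<1/10$, a uniformly dense set of data on the circle admits a continuum of weak solutions of class $C^\alpha$. They are obtained by convex integration with exact two-phase waves as building blocks.
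\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Setup and background}
This paper concerns the \emph{half-wave maps equation}
\begin{equation*}\tag{HWM}\label{HWM}
\boxed{\pt_tU=-\tfrac i2\,[U,|D|U]\quad\text{with}\quad(t,x)\in\R\times\R}
\end{equation*}
Here $|D|=\sqrt{-\pt_x^2}$, and $U$ takes values in the complex Grassmannian
\[
\Gr=\{U\in\C^{d\times d}:\ U^*=U,\ U^2=1,\ \tr U=d-2k\},\qquad 1\le k\le d-1 .
\]
For $d=2$ we write $U=u\cdot\sigma$ with the Pauli matrices $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ and obtain
\begin{equation}\label{vec}
\pt_tu=u\times|D|u,\qquad u(t,x)\in\Sp .
\end{equation}
Maps on $\T=\R/2\pi\mathbb Z$ are regarded as periodic maps on $\R$.

Equation \eqref{vec} was introduced in \cite{ZS,LS}. It is quasilinear and has no dispersion. Its energy $\|U\|_{\dot H^{1/2}}^2$ is invariant under the scaling $U(\lambda t,\lambda x)$. The main known facts about the Cauchy problem are the following.
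\begin{itemize}
\item \emph{Rational data.} G\'erard and Lenzmann found a Lax pair \cite{GL18} and an explicit formula of the kind introduced in \cite{G}. They deduced that rational data give global smooth solutions on $\R$ \cite{GL24} and on $\T$ \cite{GL26a}.
\item \emph{Finite energy.} The rational flow extends continuously to the energy space. This was proved on $\T$ in \cite{GL26a}, and on $\R$ by Tang--Tian \cite{TT} (for constants plus $H^{1/2}$) and by G\'erard--Lenzmann \cite{GL26b}.
\item \emph{Ill-posedness.} There is no continuous extension to $H^s$ for $s<1/2$ \cite{TT}. The counterexample is a step function with two antipodal values.
\end{itemize}

Two questions remain at low regularity. The first is whether finite energy is needed at all. The scaling-critical spaces go on from $\dot H^{1/2}$ up to $\BMO$, and the flow of the related cubic Szeg\H o equation extends far below its energy space \cite{GP}. For \eqref{HWM} we know of no general existence result for continuous data, and of no global one for general smooth data of infinite energy. The second question is whether a weak solution is determined by its initial datum. In the works above, uniqueness refers to the extension of the flow. We answer both questions in the negative.

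\subsection{Global well-posedness without finite energy}
Let $\MM$ be the set of measurable maps $\R\to\Gr$, with the distance given by
\[
\|W\|_\omega^2=\int_\R\tr(W^*W)\,\omega\,dx,\qquad\omega(x)=(1+x^2)^{-1}.
\]
Convergence in $\MM$ is the same as convergence in $L^2_{\rm loc}$. Equation \eqref{HWM} has a weak formulation on all of $\MM$; see Section \ref{sec:weak}. A solution is called \emph{classical} if it is smooth and all its derivatives are bounded on compact time intervals. The rational solutions of \cite{GL24,GL26a} are classical.

Let $\VMO$ be the closure of $C_c^\infty(\R)$ in $\BMO(\R)$. Our phase space is
\[
\boxed{\VV=\{U\in\MM:\ \chi U\in\VMO\text{ for all }\chi\in C_c^\infty(\R)\}}
\]
We say that $U_n\to U$ in $\VV$ if $U_n\to U$ in $\MM$ and $\|\chi(U_n-U)\|_{\BMO}\to0$ for all such $\chi$. The space $\VV$ contains every continuous map and every map in $H^{1/2}_{\rm loc}$.

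Let $\Pi$ be the orthogonal projection onto the Hardy space $L^2_+=L^2_+(\R;\C^d)$ of functions with non-negative frequencies. The Lax operator is $T_Uf=\Pi(Uf)$ on $L^2_+$.

\begin{theorem}[Global well-posedness in local VMO]\label{thm:gwp}
There is a unique map $\Phi:\R\times\VV\to\VV$ with properties {\rm(i)} and {\rm(ii)}, where $U(t)=\Phi_t(U_0)$.
\begin{enumerate}
\item[(i)] \textbf{Solution:} $U$ is a weak solution of \eqref{HWM} with $U(0)=U_0$. Any classical solution with datum $U_0$ coincides with $U$ on its interval of existence.
\item[(ii)] \textbf{Continuity in $L^2_{\rm loc}$:} If $t_n\to t$ and $U_{0,n}\to U_0$ in $\MM$, with $U_{0,n},U_0\in\VV$, then $\Phi_{t_n}(U_{0,n})\to\Phi_t(U_0)$ in $\MM$.
\end{enumerate}
This map has the following further properties.
\begin{enumerate}
\item[(iii)] \textbf{Flow on $\VV$:} $\Phi$ is jointly continuous for convergence in $\VV$, and $\Phi_{t+t'}=\Phi_{t'}\circ\Phi_t$.
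\item[(iv)] \textbf{Lax evolution:} $T_{U(t)}$ is unitarily equivalent to $T_{U_0}$, and $\|U(t)\|_{\BMO}\sim_d\|U_0\|_{\BMO}$ for all $t\in\R$.
\end{enumerate}
\end{theorem}

\begin{remarks}
1) By uniqueness, $\Phi_t$ commutes with translations, so the theorem includes the problem on $\T$. The flows of \cite{GL26a,TT,GL26b} are limits of rational solutions and hence are restrictions of $\Phi$.

2) Continuous quasi-periodic maps, continuous domain walls and Brownian paths on $\Sp$ are all admissible data. The solution is always given by formula \eqref{EF} below. We do not claim that continuity or higher regularity of the datum persists.
\end{remarks}

\subsection{Breakdown at jumps}
Vanishing mean oscillation cannot be replaced by small mean oscillation.

\begin{theorem}[One jump destroys the flow]\label{thm:jump}
Let $U_0\in\MM$. Suppose there are $x_0\in\R$, $\theta\in(0,1]$ and $U_+\neq U_-$ in $\Gr$ with
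\[
|U_0(x_0\pm y)-U_\pm|\le Cy^\theta\quad\text{for a.e. }y>0 .
\]
Let $U_{0,n}\in\VV$ converge to $U_0$ in $\MM$. Then, for every $t\ne0$, the sequence $\Phi_t(U_{0,n})$ has a weak-$*$ limit in $L^\infty$ that lies outside $\Gr$ on a set of positive measure. In particular, no subsequence converges in $L^2_{\rm loc}$.
\end{theorem}

Thus the flow extends continuously to a piecewise H\"older datum if and only if that datum is continuous. The example in \cite{TT} is a special case, in which antipodality reduces the problem to a scalar one. Here the jump may be arbitrarily small, and $U_0$ is arbitrary away from $x_0$.

\subsection{Non-uniqueness of weak solutions}
The next result shows that uniqueness in Theorem \ref{thm:gwp} cannot be made unconditional.

\begin{theorem}[Non-uniqueness in H\"older spaces]\label{thm:wild}
Let $0<\alpha<1/10$ and $t_*,\varepsilon>0$. Let $\bar u:I\times\T\to\Sp$ be a smooth solution of \eqref{vec} on an open interval $I\supset[0,t_*]$. Then there is a continuum of distinct weak solutions
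\[
u\in C^\alpha([0,t_*]\times\T;\Sp)\quad\text{with}\quad\|u-\bar u\|_{C^\alpha}<\varepsilon,
\]
all of which coincide for $0\le t\le t_*/2$. In particular, the data with a continuum of $C^\alpha$ weak solutions on $[0,t_*]$ are dense in $C^0(\T;\Sp)$.
\end{theorem}

\begin{remarks}
1) By Theorem \ref{thm:gwp}, at most one member of each family is a limit of smooth solutions in $C([0,t_*];L^2(\T))$. Adding a constant diagonal block gives non-uniqueness for every target $\Gr$.

2) We know of no earlier non-uniqueness result for \eqref{HWM}. In dimensions at least three, a uniqueness theorem is proved in \cite{ERS}.

3) We do not claim that $1/10$ is optimal. Uniqueness among weak solutions of finite energy, which is left aside in \cite{GL26b}, is not treated here.
\end{remarks}

\subsection{Strategy of the proofs}
For any $U_0\in\MM$, the operator $x+tT_{U_0}$ generates a semigroup of isometries on $L^2_+$. The \emph{stability principle} of \cite{GL26a,GL26b} says that the operator in the explicit formula is unitary exactly when this semigroup has no unitary part. We first give a version of the formula that needs no decay. We then constrain the unitary part by a virial identity. Chen and Lenzmann \cite[Lemma 4.1]{CL} use this technique on unimodular eigenvectors for the Calogero--Sutherland derivative NLS. Here the unitary part may have continuous spectrum, and the identity yields a monotone quantity along its orbits. For $U_0\in\VV$, local compactness of the Hankel operator forces this quantity to be constant, and the unitary part vanishes. At a jump we construct a non-trivial unitary part by scattering theory.

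Theorem \ref{thm:wild} rests on an iteration in the style of Nash \cite{N} and De Lellis--Sz\'ekelyhidi \cite{DS}. For convex integration in local one-dimensional conservation laws, see \cite{CVY,K}. At each step we insert a rapidly oscillating \emph{exact} solution of \eqref{vec}, whose mean flux cancels the previous error. The main point is to construct such solutions with freely adjustable mean and flux but with \emph{fixed} frequencies, so that they can be modulated in space and time.

\section{Weak solutions and Hankel operators}\label{sec:weak}

Let $\mathcal T$ be the space of $\phi\in C^2(\R)$ with $\|\phi\|_{\mathcal T}=\sup\omega^{-1}(|\phi|+|\phi'|+|\phi''|)<\infty$. For matrix-valued $V,W$ put
\[
\NN_\phi(V,W)=\frac i{2\pi}\,\mathrm{p.v.}\!\iint\frac{\phi(x)-\phi(y)}{(x-y)^2}\,V(x)W(y)\,dx\,dy .
\]
Recall that $|D|f(x)=\frac1\pi\,\mathrm{p.v.}\int\frac{f(x)-f(y)}{(x-y)^2}dy$. If $U,U',U''$ are bounded, symmetrization gives $\NN_\phi(U,U)=-\frac i2\int\phi\,[U,|D|U]$.

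\begin{lemma}\label{lem:bil}
We have $|\NN_\phi(V,W)|\lesssim\|\phi\|_{\mathcal T}\|V\|_\omega\|W\|_\omega$.
\end{lemma}

\begin{proof}
On $|x-y|>1$, use the Cauchy--Schwarz inequality and $\int_{|x-y|>1}\omega(x)(x-y)^{-2}dx\lesssim\omega(y)$. On $|x-y|\le1$, the kernel equals $\phi'(x)/(x-y)+O(\|\phi\|_{\mathcal T}\,\omega(x))$. The truncated Hilbert transform is bounded on $L^2(\omega\,dx)$, because $\omega(x)\sim\omega(y)$ for $|x-y|\le1$.
\end{proof}

We call $U\in C(I;\MM)$ a \emph{weak solution} if
\begin{equation}\label{weak}
\frac d{dt}\int\phi\,U(t)\,dx=\NN_\phi(U(t),U(t))\quad\text{for all }\phi\in C_c^\infty(\R).
\end{equation}
By the splitting above and dominated convergence, \eqref{weak} then holds for all $\phi\in\mathcal T$.

Rational maps are dense in $\MM$. Indeed, maps that are continuous on the circle $\R\cup\{\infty\}$ are dense, since $\Gr$ is connected. For such a map, the $(-1)$-eigenspaces form a trivial complex bundle. Approximate a frame uniformly by a rational one $E$, and take $1-2E(E^*E)^{-1}E^*$.

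\begin{lemma}[Weak--strong uniqueness]\label{lem:ws}
A weak solution $U$ and a classical solution $V$ with the same datum coincide.
\end{lemma}

\begin{proof}
Let $W=U-V$. For smooth $U$, cyclicity of the trace gives
\[
\tr(V[U,|D|U])+\tr(U[V,|D|V])=\tr(V[W,|D|W]).
\]
After integration against $\omega$, this identity extends to all $U\in\MM$ by density and Lemma \ref{lem:bil}. Now $\|W\|_\omega^2=2\pi d-2\int\omega\tr(UV)$. Testing \eqref{weak} with the entries of $\omega V(t)$, we get $|\frac d{dt}\|W\|_\omega^2|\lesssim_V\|W\|_\omega^2$ on compact time intervals. Gronwall's lemma gives $W=0$.
\end{proof}

We will use the following form of the nonlinearity twice. Let $U=M+P+P^*$ be smooth, where $M$ is constant, $P$ has non-negative frequencies and $U^2$ is a constant scalar. Then $|D|U=-i(P_x-P_x^*)$ and $UU_x+U_xU=0$. Hence
\begin{equation}\label{chiral}
-\tfrac i2[U,|D|U]=-(UP_x+P_x^*U).
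\end{equation}

Let $X$ be multiplication by $x$ on $L^2_+$, with domain $\{f\in L^2_+:xf\in L^2\}$. Define
\[
H_Uf=(1-\Pi)(Uf),\qquad K_U=H_U(X+i)^{-1}.
\]
If $U$ is Hermitian and $U^2=1$, then
\begin{equation}\label{key}
\|T_Uf\|^2+\|H_Uf\|^2=\|f\|^2 .
\end{equation}
For bounded Hermitian $B$, it is classical that $\|H_B\|=\|[\Pi,B]\|\sim\|B\|_{\BMO}$ \cite{CRW}, and that these operators are compact if and only if $B\in\VMO$ \cite{U}. We also recall that $CY_n\to CY$ in norm if $C$ is compact and $Y_n^*\to Y^*$ strongly.

\begin{lemma}\label{lem:hankel}
Let $U$ be bounded and Hermitian. Then $K_U$ is compact if and only if $\chi U\in\VMO$ for all $\chi\in C_c^\infty$. For $U_n,U\in\VV$ with $U_n\to U$ in $\MM$, convergence in $\VV$ is equivalent to $\|K_{U_n}-K_U\|\to0$.
\end{lemma}

\begin{proof}
If $0\le\chi\le1$ and $\chi=1$ on $[-R,R]$, then $\|K_U-H_{\chi U}(X+i)^{-1}\|\le\|U\|_\infty/R$. This gives one direction of both statements. For the other, take $\chi$ real, put $\psi=(x+i)\chi$, and write
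\[
H_{\chi U}=\psi K_U-[\Pi,\psi]\,\frac U{x+i}.
\]
The commutator is compact, and multiplication by $U_n$ converges strongly to multiplication by $U$.
\end{proof}

\section{Explicit formula and stability principle for measurable data}\label{sec:EF}

Fix $U_0\in\MM$ and $t\in\R$, and write
\[
T=T_{U_0},\qquad A=X+tT .
\]
The operator $iX$ generates the shift semigroup $S(s)=e^{isx}$, $s\ge0$. Its bounded perturbation $iA$ generates a semigroup $\Sigma(s)$, which consists of isometries because $A$ is symmetric. In particular, $\|(A-\bar z)^{-1}\|\le1/\operatorname{Im}z$ for $z\in\C_+$.

\begin{lemma}[Virial identity]\label{lem:virial}
For all $s\ge0$,
\[
\boxed{\Sigma(s)^*\,T\,\Sigma(s)=T}
\]
\end{lemma}

\begin{proof}
For $f,g\in\dom X$, both $\langle TXf,g\rangle$ and $\langle Tf,Xg\rangle$ equal $\int x\,g^*U_0f$. Hence $\langle TAf,g\rangle=\langle Tf,Ag\rangle$, and so $\langle T\Sigma(s)f,\Sigma(s)g\rangle$ has zero derivative in $s$.
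\end{proof}

For $z\in\C_+$ let $k_z(x)=(x-\bar z)^{-1}$. We have $\ker(X^*-\bar z)=k_z\C^d$ and $\dom X^*=\dom X\dotplus k_z\C^d$. Regard $k_z$ as a scalar matrix, let operators act column by column, and define
\begin{equation}\label{h}
h_z=h_z(t)=k_z-t(A-\bar z)^{-1}Tk_z .
\end{equation}
For $\xi\in\C^d$, the function $h_z\xi$ is the only element of $\ker(A^*-\bar z)$ that differs from $k_z\xi$ by an element of $\dom X$. Hence $\ker(A^*-\bar z)=h_z\C^d$.

\begin{proposition}[Wold decomposition]\label{prop:wold}
The map $k_z\xi\mapsto h_z\xi$ extends to an isometry $\Omega=\Omega_t$ of $L^2_+$ with $\Sigma(s)\Omega=\Omega S(s)$. The subspace $\Hu=(\ran\Omega)^\perp$ reduces $\Sigma(s)$, the part of $A$ in $\Hu$ is self-adjoint, and
\begin{equation}\label{Hu}
\Hu=\bigcap_{s\ge0}\ran\Sigma(s).
\end{equation}
\end{proposition}

\begin{proof}
The form $\langle X^*f,g\rangle-\langle f,X^*g\rangle$ is unchanged if $X^*$ is replaced by $A^*$. It vanishes if $f$ or $g$ lies in $\dom X$. Therefore
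\[
(\bar w-z)\langle h_w\xi,h_z\xi'\rangle=(\bar w-z)\langle k_w\xi,k_z\xi'\rangle .
\]
The functions $k_z\xi$ span a dense subspace, so $\Omega$ is a well-defined isometry.

From $\Sigma(s)^*h_z=e^{-is\bar z}h_z$ we get $\Sigma(s)^*\Omega=\Omega S(s)^*$. Thus $\Omega^*\Sigma(s)\Omega=S(s)$ is isometric, which forces $\Sigma(s)\Omega=\Omega S(s)$. So $\ran\Omega$ is reducing. It contains all deficiency vectors of $A$, so $A$ is self-adjoint on $\Hu$. Finally, \eqref{Hu} follows from $\bigcap_s\ran S(s)=\{0\}$.
\end{proof}

The operator $\Omega_t^*$ is the propagator used in \cite{TT,GL26b}. By Lemma \ref{lem:virial}, the self-adjoint contraction $B=\Omega^*T\Omega$ satisfies $S(s)^*BS(s)=B$. By the Brown--Halmos argument it is a Toeplitz operator: its form extends consistently to the dense subspace $\bigcup_se^{-isx}L^2_+$ of $L^2$, and the resulting contraction commutes with every $e^{isx}$. We may therefore \emph{define} a Hermitian function $\Phi_t(U_0)$, of operator norm at most $1$ a.e., by
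\begin{equation}\label{def}
T_{\Phi_t(U_0)}=\Omega_t^*\,T_{U_0}\,\Omega_t .
\end{equation}
Its Poisson integral is given by the explicit formula
\begin{equation*}\tag{EF}\label{EF}
\boxed{\int_\R\frac{\Phi_t(U_0)(x)}{|x-z|^2}\,dx=\int_\R h_z(t)^*\,U_0\,h_z(t)\,dx\quad\text{for }z\in\C_+}
\end{equation*}

\begin{lemma}\label{lem:cont}
Let $t_n\to t$ and $U_{0,n}\to U_0$ in $\MM$. Then the corresponding isometries $\Omega_n$ converge strongly to $\Omega$, and $\Phi_{t_n}(U_{0,n})\to\Phi_t(U_0)$ weak-$*$ in $L^\infty$.
\end{lemma}

\begin{proof}
The operators $T_{U_{0,n}}$ converge strongly. By the resolvent identity, the functions \eqref{h} converge in $L^2$. Now use \eqref{EF} and the fact that Poisson kernels span a dense subspace of $L^1$.
\end{proof}

\begin{lemma}[Stability criterion]\label{lem:crit}
If $T\Hu\subset\Hu$, or if $\Phi_t(U_0)^2=1$ a.e., then $\Hu=\{0\}$.
\end{lemma}

\begin{proof}
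Suppose $T\Hu\subset\Hu$. Then $X=A-tT$ is self-adjoint on $\Hu$. So every $f\in\Hu$ lies in $\ran(X-z)$ for all $z\in\C_+$. This means $f(z)=0$ for all $z$, whence $f=0$.

Next, $e^{-isx}\Pi e^{isx}\to1$ strongly on $L^2$ as $s\to\infty$. Hence, for every bounded symbol $U$,
\begin{equation}\label{symbol}
\lim_{s\to\infty}\|T_US(s)f\|=\|Uf\| .
\end{equation}
Suppose $U=\Phi_t(U_0)$ satisfies $U^2=1$, and let $P_{\rm u}$ be the orthogonal projection onto $\Hu$. Lemma \ref{lem:virial} gives $P_{\rm u}T\Omega f=\Sigma(s)^*P_{\rm u}T\Omega S(s)f$. Thus
\[
\|P_{\rm u}T\Omega f\|^2\le\|P_{\rm u}T\Omega S(s)f\|^2\le\|f\|^2-\|T_US(s)f\|^2\to0 .
\]
So $T$ preserves $\ran\Omega$, hence also $\Hu$, and the first part applies.
\end{proof}

\section{Global well-posedness}

\subsection{Absence of a unitary part}

\begin{proposition}\label{prop:unitary}
If $U_0\in\VV$, then $\Omega_t$ is unitary and $\Phi_t(U_0)\in\VV$ for all $t\in\R$.
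\end{proposition}

\begin{proof}
By Lemma \ref{lem:hankel}, the following operator is compact:
\begin{equation}\label{C}
C=H_{U_0}(A+i)^{-1}=K_{U_0}\big(1-tT(A+i)^{-1}\big).
\end{equation}

\textbf{Step 1.} On $\Hu$, the semigroup extends to a unitary group $e^{isA}$. Let $g\in\Hu$ and put $f_s=e^{isA}(A+i)^{-1}g$ for $s\in\R$. The virial identity gives
\begin{equation}\label{mono}
Tf_{s-r}=\Sigma(r)^*Tf_s\quad\text{for }r\ge0 .
\end{equation}
So $\|Tf_s\|$ is non-decreasing. By \eqref{key}, the bounded function
\[
q(s)=\|H_{U_0}f_s\|^2=\|Ce^{isA}g\|^2
\]
is non-increasing. On the other hand,
\[
\lim_{R\to+\infty}\frac1R\int_0^Rq=\lim_{R\to+\infty}\frac1R\int_{-R}^0q=\sum_{\lambda}\|C\,\mathbf 1_{\{\lambda\}}(A|_{\Hu})\,g\|^2 .
\]
For $C$ of rank one, this is Wiener's theorem on Fourier transforms of measures. For compact $C$ it follows from the singular value decomposition. Hence $q$ has equal limits at $\pm\infty$ and is constant.

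Now \eqref{mono} shows that $\|\Sigma(r)^*Tf_0\|=\|Tf_0\|$. That is, $Tf_0\in\ran\Sigma(r)$ for all $r\ge0$, and $Tf_0\in\Hu$ by \eqref{Hu}. The vectors $f_0$ are dense in $\Hu$, so Lemma \ref{lem:crit} gives $\Hu=\{0\}$.

\textbf{Step 2.} Let $U=\Phi_t(U_0)$, and let $f=(X+i)^{-1}g$ with $g\in L^2_+$. Since $\Omega$ is unitary, \eqref{key} and \eqref{def} yield
\[
\|f\|^2-\|T_US(s)f\|^2=\|H_{U_0}\Omega S(s)f\|^2=\|C\Omega S(s)g\|^2 .
\]
The right side tends to zero as $s\to\infty$, because $S(s)g\rightharpoonup0$. By \eqref{symbol}, $\|Uf\|=\|f\|$. Since $U^2\le1$, the choice $f=k_i^2\xi$ gives $U^2=1$ a.e. Taking $s=0$ above, we then find
\begin{equation}\label{KU}
\|K_Ug\|=\|C\Omega g\| .
\end{equation}
So $K_U$ is compact and $U$ is locally in $\VMO$. An integer-valued function of vanishing mean oscillation on an interval is constant \cite{BN}. Hence $\tr U$ is constant in $x$. It is continuous in $t$ by Lemma \ref{lem:cont}, so it equals $d-2k$.
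\end{proof}

\subsection{Proof of Theorem \ref{thm:gwp}}
Property (iv) follows from \eqref{def} and \eqref{key}, which give $\|H_{U(t)}\|=\|H_{U_0}\|$. Property (ii) follows from Lemma \ref{lem:cont}, since all elements of $\MM$ have the same norm $\|\cdot\|_\omega$. The map $\Phi$ is determined by (i) and (ii), because rational data are dense in $\MM$ and have global classical solutions \cite{GL24}. It remains to prove (i) and (iii).

\medskip
\textbf{Step 1 (group property).} The characterization of $h_z$ after \eqref{h} gives
\[
h_z(t+t')=h_z(t)-t'(A+t'T-\bar z)^{-1}Th_z(t).
\]
The unitary operator $\Omega_t^*$ carries $A$, $T$ and $h_z(t)$ to $X$, $T_{U(t)}$ and $k_z$. So $\Omega_t^*h_z(t+t')$ is the function \eqref{h} for the datum $U(t)$ at time $t'$. By \eqref{EF}, $\Phi_{t+t'}(U_0)=\Phi_{t'}(U(t))$.

\medskip
\textbf{Step 2 (the equation).} For a datum $U\in\MM$ we have $h_z(t)=k_z-t\,k_zT_Uk_z+O(t^2)$ in $L^2_+$. With $\phi=|k_z|^2$, so that $\phi'=-(k_z+\bar k_z)\phi$, formula \eqref{EF} gives
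\begin{equation}\label{der}
\frac d{dt}\Big|_{t=0}\int\phi\,\Phi_t(U)=-\int(k_z+\bar k_z)\,(T_Uk_z)^*(T_Uk_z).
\end{equation}
We claim that the right side equals $\NN_\phi(U,U)$. Both expressions are continuous on $\MM$, so we may assume that $U$ is rational.

Write $U=P+Q$, where $P$ and $Q$ are bounded and holomorphic on $\C_+$ and $\C_-$ respectively, and $Q(\bar z)=0$. Then $Q-P^*$ is constant and $T_Uk_z=k_zP$. The right side of \eqref{der} becomes
\[
\int\phi'P^*P=-\int\phi\,(P^*P_x+P_x^*P).
\]
The function $(U-P^*)P_x=Q^*P_x$ extends to a bounded holomorphic function on $\C_+$ that vanishes at $z$. By Poisson's formula, its integral against $\phi$ is zero. The last display therefore equals $-\int\phi\,(UP_x+P_x^*U)$, and \eqref{chiral} proves the claim.

By Step 1, \eqref{weak} now holds at all times for all Poisson kernels. By superposition it holds for the Poisson regularizations of any $\psi\in C_c^\infty$, and these converge to $\psi$ in $\mathcal T$. Together with Lemma \ref{lem:ws}, this proves (i).

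\medskip
\textbf{Step 3 (continuity in $\VV$).} Let $t_n\to t$ and $U_{0,n}\to U_0$ in $\VV$. Put $K_n=K_{\Phi_{t_n}(U_{0,n})}$ and $K=K_{\Phi_t(U_0)}$. By \eqref{C} and \eqref{KU},
\[
\|K_ng\|=\|K_{U_{0,n}}Y_ng\|,\qquad Y_n=\Omega_n-t_nT_{U_{0,n}}\Omega_n(X+i)^{-1}.
\]
The unitary operators $\Omega_n$ converge strongly to a unitary operator. So their adjoints converge strongly, and so do the $Y_n^*$. Also $K_{U_{0,n}}$ converges in norm to a compact operator. It follows that $K_n^*K_n\to K^*K$ in norm.

By (ii), $K_n\to K$ strongly. For every orthogonal projection $E$ of finite rank we thus obtain $\limsup\|K_n-K\|\le2\|K(1-E)\|$. Since $K$ is compact, $K_n\to K$ in norm, and Lemma \ref{lem:hankel} gives (iii). \qed

\section{Breakdown at jumps}

We now prove Theorem \ref{thm:jump}. The argument is Cook's method applied to the Mellin symbol of the jump. For the scattering channels created by jumps of scalar Toeplitz symbols, see \cite{SY}.

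We may assume $x_0=0$. Fix $t\neq0$. By Lemma \ref{lem:cont}, the weak-$*$ limit is the function $\Phi_t(U_0)$ defined in \eqref{def}. By Lemma \ref{lem:crit}, it suffices to show that $\Hu\neq\{0\}$.

\medskip
\textbf{Step 1.} Let $T_0$ be the Toeplitz operator whose symbol equals $U_\pm$ for $\pm x>0$. Identify $L^2_+$ with $L^2(\R_\eta;\C^d)$ through $f\mapsto e^{\eta/2}\widehat f(e^\eta)$. Then $X$ acts as $ie^{-\eta}(\pt_\eta-\frac12)$. The operator $T_{\operatorname{sgn}}$ acts as convolution with $\mathrm{p.v.}\,(2\pi i\sinh(\eta/2))^{-1}$. Hence $T_0$ is the Fourier multiplier in $\eta$ with symbol
\[
\mathsf T(p)=\tfrac12(U_++U_-)-\tfrac12(U_+-U_-)\tanh(\pi p).
\]
By Rellich's theorem, $\mathsf T(p)$ has analytic eigenvalues and eigenvectors. The trace of $\mathsf T(p)$ is constant, while that of $\mathsf T(p)^2$ is not. So derivatives of both signs occur among the eigenvalues. We can therefore choose an eigenvalue branch $\lambda(p)$ and $0\ne a\in C_c^\infty(\R;\C^d)$ with
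\[
\mathsf T(p)a(p)=\lambda(p)a(p),\qquad t\lambda'(p)\ge2c>0\ \text{ on }\operatorname{supp}a .
\]

\textbf{Step 2.} Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put
\[
\psi_s(\eta)=\int e^{ip\eta-ist\lambda(p)}a(p)\,dp,\qquad g_s(\eta)=\chi(\eta-cs)\psi_s(\eta).
\]
Then $(\pt_s+itT_0)\psi_s=0$, and the $L^2$ and $H^1$ norms of $\psi_s$ are constant. For large $s$ and $\eta\le cs+1$, the $p$-derivative of the phase has size $\gtrsim s+|\eta|$. Integration by parts gives
\[
\|g_s-\psi_s\|+\|\pt_s(g_s-\psi_s)\|=O(s^{-2}).
\]
Moreover, $g_s\in\dom X$ and $\|Xg_s\|\lesssim e^{-cs}$. The hypothesis on $U_0$ and H\"older's inequality give $\|(T-T_0)g_s\|\lesssim\||x|^\theta g_s\|\lesssim e^{-\theta cs}$. Consequently
\[
\Big\|\frac d{ds}\Sigma(s)g_s\Big\|=\|(\pt_s+iX+itT)g_s\|=O(s^{-2}).
\]
So $\Sigma(s)g_s$ converges as $s\to\infty$ to a vector of norm $\|\psi_0\|>0$. This vector lies in each of the closed subspaces $\ran\Sigma(s)$, hence in $\Hu$. \qed

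\section{Non-uniqueness of weak solutions}

In this section we work with \eqref{vec} on $\T$. We write $\Hi$ for the Hilbert transform, so that $|D|=\Hi\pt_x$. Brackets $\langle\cdot\rangle$ denote the mean in a fast variable $y\in\T$.

\subsection{Two-phase waves with prescribed flux}
For small $\eta_0>0$, let $\mathcal P$ be the compact set of $(\delta,\rho,n,f)\in\R\times\R\times\Sp\times\R^3$ with
\[
|\delta|,\quad|\rho-1|,\quad\big||f|-1\big|,\quad|n\cdot f|\ \le\ \eta_0 .
\]
To these parameters we attach
\begin{equation}\label{rvm}
r=\sqrt{1-2\delta^4},\qquad v=\sqrt{r^2-4\delta^2},\qquad m=\sqrt{r^2-2\delta^2\rho}\;n .
\end{equation}

\begin{proposition}[Building blocks]\label{prop:waves}
If $\eta_0$ is small, there is a smooth map $\mathcal W:\mathcal P\times\T^2_{\tau,y}\to\R^3$ such that $W=\delta\,\mathcal W$ satisfies $\langle W\rangle=0$, $|m+W|=r$, and
\begin{equation}\label{waves}
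\boxed{v\,\pt_\tau W=(m+W)\times|D_y|W,\qquad\tfrac12\langle W\times\Hi_yW\rangle=\delta^3f}
\end{equation}
\end{proposition}

Note that the frequency $v$ depends only on $\delta$. These waves are rational solutions of the type studied in \cite{GL26a}; see \cite{BKL} for their analogues on the line. We construct them directly from the transfer function of a unitary matrix, because we need smoothness up to $\delta=0$.

\begin{proof}
Apply a rotation depending smoothly on $(n,f)$. We may then assume that $f=(\varphi,0,0)$ and $m=(m_1,0,m_3)$ with $m_3>0$. The parameters are now $(\delta,\rho,\varphi,m_1)$, in a small ball around $(0,1,1,0)$.

\medskip
\textbf{Step 1 (a matrix with fixed spectrum).} Put $g=v^2-m_1^2$ and $\kappa=(\rho^2-\delta^2\varphi^2)^{1/2}$. Define
\[
v_1=-m_1,\qquad
v_2=\frac\delta{m_3}\Big((4-\rho)g-\frac{g^2\varphi^2}{\kappa^2}-\frac{\delta^2\kappa^2}4\Big)^{1/2},\qquad
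v_3=\frac{\delta^2\kappa^2-2\rho g}{2\kappa m_3}.
\]
The radicand is close to $2$, so these functions are smooth. From $m_3^2=g+(4-2\rho)\delta^2$ we obtain $v_1^2+v_2^2+v_3^2=v^2$. Consider the Hermitian matrices
\[
V=\sum_jv_j\sigma_j,\quad M=m\cdot\sigma,\quad J=r\sigma_3,\quad L=\delta(\rho-\delta\varphi\sigma_1)^{1/2},\quad
\LL=\begin{pmatrix}V&L\\L&M\end{pmatrix}.
\]
We have $L\sigma_1L=\sigma_1L^2$ and $L\sigma_3L=\delta^2\kappa\sigma_3$. Hence
\[
\tr(VLML)=2\delta^2(\kappa m_3v_3-\rho m_1^2)=\delta^4\kappa^2-2\delta^2\rho v^2 .
\]
It follows that $\tr\LL=0$, $\tr\LL^3=3\tr((V+M)L^2)=0$, and
\begin{align*}
\tr\LL^2&=2v^2+2|m|^2+4\delta^2\rho=2v^2+2r^2,\\
\tr\LL^4&=2v^4+2|m|^4+8\delta^2\rho(v^2+|m|^2)+4\delta^4(\rho^2+\delta^2\varphi^2)+4\tr(VLML)\\
&=2v^4+2r^4 .
\end{align*}
So the eigenvalues of $\LL$ are $\pm v$ and $\pm r$.

For $\delta\neq0$, the matrix $\mathsf P=(r^2-\LL^2)/(4\delta^2)$ is an orthogonal projection. It is therefore bounded, and by Taylor's formula it extends smoothly to $\delta=0$. So do the four rank-one eigenprojections $\frac12\mathsf P(1\pm\LL/v)$ and $\frac12(1-\mathsf P)(1\pm\LL/r)$. Choosing smooth unit eigenvectors of $\LL$ and of $V$, we obtain a smooth unitary matrix
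\[
G=\begin{pmatrix}\sA&\sB\\\sC&\sD\end{pmatrix}\quad\text{with}\quad\LL G=G\diag(V,J),\qquad\mathsf P=G\diag(1,0)G^*.
\]
The upper blocks of these identities read
\begin{equation}\label{blocks}
V\sA+L\sC=\sA V,\qquad V\sB+L\sD=\sB J,\qquad\sA\sA^*=1-\tfrac14(\rho-\delta\varphi\sigma_1).
\end{equation}
In particular, $\|\sA\|\le9/10$ for small $\eta_0$.

\medskip
\textbf{Step 2 (the constraint).} The unitary matrix $Z=\exp(i(y-\tau V/v))$ is $2\pi$-periodic in $\tau$ and $y$. Define
\begin{gather*}
R=(Z^*-\sA)^{-1},\qquad\Psi=R\sB,\qquad\Theta=\sC\Psi+\sD,\qquad E=\sC(1-Z\sA)^{-1}=\sC RZ^*,\\
P=\sC RL=\sum_{j\ge0}\sC(Z\sA)^jZL,\qquad U=M+P+P^*.
\end{gather*}
The $j$-th term of $P$ has $y$-frequency $j+1$, and $P/\delta$ is smooth in all variables. By definition,
\[
G\binom\Psi1=\binom{Z^*\Psi}\Theta .
\]
Since $G$ is unitary, this gives $\Theta^*\Theta=1$. Applying $G^*$ gives $\Psi=\sA^*Z^*\Psi+\sC^*\Theta$, that is, $\Psi=E^*\Theta$. Evaluating the quadratic forms of $G^*\LL G=\diag(V,J)$ on $\binom\Psi1$ gives
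\[
J=\Psi^*ZL\Theta+\Theta^*LZ^*\Psi+\Theta^*M\Theta=\Theta^*U\Theta .
\]
So $U$ has eigenvalues $\pm r$. We define $W$ by $U=(m+W)\cdot\sigma$. Then $W/\delta$ is smooth, $\langle W\rangle=0$ and $|m+W|=r$.

\medskip
\textbf{Step 3 (the equation).} Since $V$ commutes with $Z$, \eqref{blocks} implies
\[
(Z^*-\sA)(\Psi J-V\Psi)=\sB J-V\sB+L\sC\Psi=L\Theta .
\]
Put $Y=RL$. Multiply by $R$ on the left and $\Theta^*$ on the right, and take adjoints. This gives $UE=EV+Y^*$. Differentiating $R$, we find $P_y=iEY$ and $vP_\tau=-iEVY$. Therefore
\[
UP_y=-vP_\tau+iY^*Y .
\]
Adding the adjoint gives $vU_\tau=-(UP_y+P_y^*U)$. By \eqref{chiral}, this is the first identity in \eqref{waves}.

\medskip
\textbf{Step 4 (the flux).} We have $\sC^*\sC=1-(Z\sA)^*(Z\sA)$. So the Parseval sum for $P$ telescopes:
\[
\langle P^*P\rangle=L^2=\delta^2\rho-\delta^3\varphi\sigma_1 .
\]
On the other hand, $P=\frac12(W+i\Hi_yW)\cdot\sigma$. Hence the traceless part of $P^*P$ is $-\frac12(W\times\Hi_yW)\cdot\sigma$. This proves the second identity.
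\end{proof}

\subsection{The iteration step}
Let $\bar u,\alpha,t_*$ be as in Theorem \ref{thm:wild}. Oriented plane bundles over $I\times\T$ are trivial, so there is a smooth unit vector field $b(t,x)\perp\bar u(t,x)$. Fix $\beta,\gamma$ and an integer $\ell$ with
\[
\alpha<\beta,\qquad0<\gamma<\beta,\qquad10\beta+3\gamma<1,\qquad\gamma(\ell-2)\ge10 .
\]
For a large integer $\lambda$, put $I_\lambda=[-1/\lambda,t_*+1/\lambda]\subset I$ and $\delta=\lambda^{-2\beta}$. We write $\|\cdot\|_j$ for the $C^j$ norm in $(t,x)$. The operator $\pt_x^{-1}$ removes the mean and takes the primitive of mean zero. It is bounded in each $\|\cdot\|_j$.

A \emph{$\lambda$-approximation} is a pair of smooth maps $u,F:I_\lambda\times\T\to\R^3$ such that
\begin{gather}
\pt_tu=u\times|D|u+\pt_xF,\label{relaxed}\\
\|u\|_j\le\lambda^j,\qquad\Big\|\frac{1-|u|^2}{2\delta^2}-1\Big\|_j+\|\delta^{-3}F-b\|_j\le\lambda^{j-\gamma}\qquad(0\le j\le\ell).\label{hyp}
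\end{gather}
Implicit constants below do not depend on $\lambda$, $u$ or $F$.

\begin{proposition}\label{prop:step}
Let $\lambda$ be large, and let $(u,F)$ be a $\lambda$-approximation with $\|u-\bar u\|_0\le\eta_0/2$. Then there is a $\lambda^2$-approximation $(u',F')$ with
\begin{equation}\label{incr}
\|u'-u\|_0+\lambda^{-2}\|u'-u\|_1\lesssim\delta,\qquad\|\pt_x^{-1}(u'-u)\|_0\lesssim\lambda^{-2}.
\end{equation}
It depends continuously on $(u,F)$ in $C^\infty$. Its value at time $t$ depends only on the values of $(u,F)$ at times within $1/\lambda$ of $t$.
\end{proposition}

\begin{proof}
Put $N=\lambda^2$ and $\mu=\lambda^{1+\gamma}\le N^{3/4}$. The value of $\delta$ at level $N$ is $\delta^2$. All new functions are considered on $I_N\times\T$.

\medskip
\textbf{Step 1 (mollification).} Let $g_*$ be the convolution of $g$ in $(t,x)$ at scale $1/\mu$. We use a fixed smooth kernel, supported in the unit ball, with integral $1$ and vanishing moments of orders $1,\dots,\ell$. Then
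\[
\|g_*\|_j\lesssim\mu^j\|g\|_0,\qquad\|g-g_*\|_j\lesssim\mu^{-j'}\|g\|_{j+j'}\quad(j'\le\ell).
\]
Set $m=u_*$, so that $\|u-m\|_2\lesssim\lambda^{2-\gamma(\ell-2)}\le\lambda^{-8}$. Define
\[
E_1=(u\times|D|u)_*-m\times|D|m,\qquad E_2=(|u|^2)_*-|m|^2 .
\]
Compare each term with its unmollified version, using \eqref{hyp} and $\||D|g\|_j\lesssim\|g\|_{j+2}$. This gives $\|E_1\|_0+\|E_2\|_0\lesssim\lambda^{-8}$. We also have $\|E_1\|_j+\|E_2\|_j\lesssim\mu^{j+2}$ for all $j$. The interpolation inequality $\|g\|_j^2\lesssim\|g\|_0\|g\|_{2j}$ then yields
\begin{equation}\label{E}
\|E_1\|_j+\|E_2\|_j\lesssim N^{-1}\mu^j\quad\text{for all }j\ge0 .
\end{equation}
Since $\Hi$ is bounded on $C^\gamma$, we have $\||D|u\|_0\lesssim\|u\|_1^{1-\gamma}\|u\|_2^\gamma\le\mu$. Hence $\||D|m\|_j\lesssim\mu^{j+1}$.

\medskip
\textbf{Step 2 (inserting the wave).} With $r$ and $v$ as in \eqref{rvm}, define
\begin{gather*}
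n=\frac m{|m|},\qquad f=\delta^{-3}F_*-\delta^3b,\\
\rho=\frac{r^2-|m|^2}{2\delta^2}=\Big(\frac{1-|u|^2}{2\delta^2}\Big)_*-\delta^2+\frac{E_2}{2\delta^2}.
\end{gather*}
By \eqref{hyp} and \eqref{E}, the differences $n-u$, $f-b$ and $\rho-1$ tend to zero uniformly as $\lambda\to\infty$. Also $|u\cdot b|\le\eta_0/2$. So $(\delta,\rho,n,f)$ takes values in $\mathcal P$, and the vector attached to it in \eqref{rvm} is our $m$. Moreover, $\|(\rho,n,f)\|_j\lesssim\mu^j$ for all $j$.

Proposition \ref{prop:waves} now gives a function $W(t,x,\tau,y)$. By the chain rule, $W/\delta$ is \emph{admissible} in the sense of Appendix \ref{app}. As there, write $[W](t,x)=W(t,x,Nvt,Nx)$. We set
\[
u'=m+[W]-\frac1{2\pi}\int_\T[W]\,dx .
\]
By Lemma \ref{lem:osc}, the last term is \emph{negligible}, meaning $O(N^{-K})$ in $\|\cdot\|_j$ for all $j$ and $K$. Hence $|u'|^2=1-2\delta^4$ up to a negligible term. For $1\le j\le\ell$ and large $\lambda$, we also have $\|u'\|_j\le C(\mu^j+\delta N^j)\le N^j$. These are the bounds on $u'$ required in \eqref{hyp}. The same lemma gives \eqref{incr}.

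\medskip
\textbf{Step 3 (the new error).} We have $\pt_tm=m\times|D|m+\pt_xF_*+E_1$ and $\pt_t[W]=[W_t]+Nv[W_\tau]$. Up to a negligible term,
\[
|D|[W]=[\Hi_yW_x]+N[|D_y|W].
\]
The terms of order $N$ cancel exactly by \eqref{waves}. Thus, up to a negligible term,
\begin{gather*}
\pt_tu'-u'\times|D|u'=\pt_xF_*+E_1+[\Gamma],\\
\Gamma=W_t-W\times|D|m-(m+W)\times\Hi_yW_x .
\end{gather*}
The terms of $\Gamma$ that are linear in $W$ have zero $y$-mean. Since $\Hi_y$ is skew-adjoint, $\langle W\times\Hi_yW_x\rangle=\langle W_x\times\Hi_yW\rangle$. Hence
\[
\langle\Gamma\rangle=-\tfrac12\pt_x\langle W\times\Hi_yW\rangle=-\pt_x(\delta^3f)=-\pt_xF_*+\delta^6\pt_xb .
\]
The old error cancels, and we are left with
\[
\pt_tu'-u'\times|D|u'=\delta^6\pt_xb+\mathcal E,\qquad\mathcal E=[\Gamma-\langle\Gamma\rangle]+E_1+\text{negligible}.
\]
The integral $\int_\T u'=\int_\T m$ is constant in time by \eqref{relaxed}, and $\int_\T u'\times|D|u'=0$. So $\mathcal E$ has mean zero in $x$, and \eqref{relaxed} holds for $u'$ with
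\[
F'=\delta^6b+\pt_x^{-1}\mathcal E .
\]
The function $(\Gamma-\langle\Gamma\rangle)/(\delta\mu)$ is admissible, and $\delta\mu\ge1$. By Lemma \ref{lem:osc} and \eqref{E},
\[
\|\delta^{-6}F'-b\|_j\lesssim\delta^{-5}\mu N^{j-1}=\lambda^{10\beta+3\gamma-1}\,N^{j-\gamma}.
\]
The exponent of $\lambda$ is negative, so \eqref{hyp} holds at level $N$ for large $\lambda$. Continuity and locality in time are clear from the construction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:wild}}

\textbf{Step 1 (initialization).} Let $w$ solve
\[
\pt_tw=\bar u\times|D|w+w\times|D|\bar u+\pt_xb,\qquad w(0)=0 .
\]
This is a linear first-order pseudodifferential system with smooth coefficients and skew-Hermitian principal symbol. It therefore has a smooth solution on $I\times\T$ \cite[Chapter 7]{Ta}. Since $|D|$ is symmetric, $\int_\T w=0$.

Fix a smooth function $\zeta(t)$ with $\zeta=0$ for $t\le2t_*/3$ and $\zeta(t_*)=1$. For a large integer $\Lambda$, put $\delta=\Lambda^{-2\beta}$ and $r_0=\sqrt{1-2\delta^2}$. For $a\in[0,1]$ define
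\[
u_0^a(t,x)=r_0\bar u(r_0t,x)+\delta^3w(t,x)+a\Lambda^{-1}\zeta(t)\cos x\;e_1,\qquad e_1=(1,0,0).
\]
The first term solves $\pt_tu=u\times|D|u$ exactly and differs from $\bar u$ by $O(\delta^2)$. Also $\Lambda^{-1}\le\delta^5$. Hence, in every $C^j$ norm,
\[
\pt_tu_0^a-u_0^a\times|D|u_0^a=\delta^3\pt_xb+\mathcal E^a,\qquad\mathcal E^a=O(\delta^5),\qquad1-|u_0^a|^2=2\delta^2+O(\delta^3).
\]
The error $\mathcal E^a$ has mean zero in $x$. Put $F_0^a=\delta^3b+\pt_x^{-1}\mathcal E^a$. Since $\gamma<2\beta$, the pair $(u_0^a,F_0^a)$ is a $\Lambda$-approximation for large $\Lambda$.

\medskip
\textbf{Step 2 (convergence).} Let $\lambda_q=\Lambda^{2^q}$. Proposition \ref{prop:step} produces $\lambda_q$-approximations $(u_q^a,F_q^a)$. Interpolation in \eqref{incr} gives
\[
\|u_q^a-\bar u\|_{C^\alpha}\lesssim\delta^2+\sum_{p\ge0}\lambda_p^{2\alpha-2\beta}.
\]
For large $\Lambda$, the left side is at most $\min(\varepsilon,\eta_0)/2$ at every stage, so the iteration continues indefinitely. The maps $u_q^a$ converge in $C^\alpha([0,t_*]\times\T)$, uniformly in $a$, to a map $u^a$. By \eqref{hyp}, $|u_q^a|\to1$ and $F_q^a\to0$ uniformly. By Lemma \ref{lem:bil}, $u^a$ is an $\Sp$-valued weak solution.

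\medskip
\textbf{Step 3 (distinct solutions).} For large $\Lambda$ we have $\sum_q1/\lambda_q<t_*/6$. Locality in time then shows that $u^a(t)$ is independent of $a$ for $t\le t_*/2$. The function
\[
c(a)=\int_\T u^a(t_*,x)\cdot e_1\,\cos x\,dx
\]
is continuous in $a$. By the second bound in \eqref{incr},
\[
c(1)-c(0)=\pi\Lambda^{-1}+O(\Lambda^{-2})\neq0 .
\]
So $c$ takes a continuum of values, and a continuum of the $u^a$ are distinct.

Finally, rational maps are dense in $C^0(\T;\Sp)$ by the frame argument of Section \ref{sec:weak}. They have global smooth solutions \cite{GL26a}. This gives the density statement. \qed

\appendix
\section{Rapidly oscillating functions}\label{app}

Let $N$ be a positive integer, $1\le\mu\le N^{3/4}$ and $|v|\le1$. A smooth function $G(t,x,\tau,y)$, periodic in $x,\tau,y$, is \emph{admissible} if
\[
\langle G\rangle=0,\qquad|\pt_{t,x}^j\pt_{\tau,y}^{j'}G|\le C_{j,j'}\,\mu^j\quad\text{for all }j,j'\ge0,
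\]
with constants independent of $N$ and $\mu$. This class is preserved by $\Hi_y$, $\pt_y$, $\pt_y^{-1}$ and $\mu^{-1}\pt_x$. Put $[G](t,x)=G(t,x,Nvt,Nx)$.

\begin{lemma}\label{lem:osc}
If $G$ is admissible, then for all $j,K\ge0$,
\begin{gather*}
\|[G]\|_j\lesssim N^j,\qquad\|\pt_x^{-1}[G]\|_j\lesssim N^{j-1},\\
\|\Hi[G]-[\Hi_yG]\|_j+\Big\|\int_\T[G]\,dx\Big\|_j\lesssim N^{-K}.
\end{gather*}
\end{lemma}

\begin{proof}
The first bound is the chain rule. For the second, write
\[
[G]=N^{-1}\pt_x[\pt_y^{-1}G]-\frac\mu N\,[\mu^{-1}\pt_x\pt_y^{-1}G].
\]
The last bracket contains an admissible function. Apply this identity four times and use $(\mu/N)^4\le N^{-1}$.

For the third bound, truncate the Fourier series of $G$ in $x$ to frequencies $|p|\le N/2$. Since $\mu/N\le N^{-1/4}$, the remainder and all its derivatives are $O(N^{-K})$ for every $K$. In the truncated function, a mode $e^{i(px+p'y)}$ with $p'\ne0$ becomes $e^{i(p+Np')x}$. Its frequency is non-zero and has the sign of $p'$. Both quantities therefore vanish for the truncated function.
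\end{proof}

\end{document}
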